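\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\E{{\sf E}}
\def\Prob{{\sf P}}
\def\RG{{\mathbb G}}
\def\PP{{\cal P}}
\def\EE{{\cal E}}
\def\FF{{\cal F}}
\def\HH{{\cal H}}
\def\MM{{\cal M}}
\def\acc{{\rm acc}}
\def\poly{{\rm poly}}
\def\cost{{\rm cost}}
\def\depth{{\rm depth}}

\title{Polynomial Testability of Dense Graphs:\\
Ground State Energies, Colorings and Removal Lemmas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the parameters and properties of dense graphs that can be
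tested with error $\eps$ from a sample of size polynomial in $1/\eps$. A
parameter is of this kind if and only if, up to $\eps$, it is the difference
of two ground state energies (generalized maximum cut values) with
$2^{\poly(1/\eps)}$ spins and polynomially bounded couplings. A property is of
this kind if and only if it can be tested by comparing two such energies.

For hereditary properties the answer involves only the graphs that have the
property. There is a polynomial removal lemma if and only if the property can
be approximated from within by $2^{\poly(1/\eps)}$ generalized colorability
properties, each with $2^{\poly(1/\eps)}$ colors. This gives a structural
answer to a problem of Alon and Fox. Both theorems come from a regularity
lemma in which the regular partitions are ground states of one spin system,
and the reduced graphs are drawn from a short list fixed in advance.
\end{abstract}

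\tableofcontents

\section{Introduction}

A large dense graph can be examined ``from the left'', by sampling a few of
its nodes, or ``from the right'', by asking how well its nodes can be colored
to fit a small weighted graph. Borgs, Chayes, Lov\'asz, S\'os and Vesztergombi
\cite{BCLSV1,BCLSV2} showed that in the limit the two methods yield the same
information. Their theory explains what can be learned from a sample of
bounded size. This paper is about what can be learned from a sample of
{\it polynomial} size. The question arises in several forms.

\smallskip

{\it Testing:} The testable graph parameters are those that are continuous in
the cut distance \cite[Theorem 6.1]{BCLSV1}. The testable graph properties
are those that reduce to Szemer\'edi partitions, by a theorem of Alon,
Fischer, Newman and Shapira \cite{AFNS}. Neither description tells us when the
sample can be small. Indeed, the cut distance loses an exponential. The
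bipartite graph of the inner product on $\mathbb F_2^m$ is within cut distance
$O(2^{-m/2})$ of a random bipartite graph, yet a rank computation on $O(m)$
sampled nodes tells them apart. Which properties have polynomial testers is
the leading problem of the survey of Gishboliner and Shapira \cite{GSsurvey}.

{\it Removal Lemmas:} Alon and Shapira \cite{AS} proved that if a graph is
$\eps$-far from a hereditary property, then a sample of bounded size is likely
to violate the property. Alon and Fox \cite{AF} asked for which hereditary
properties a sample of size $\poly(1/\eps)$ suffices. The answer is known for
one excluded subgraph \cite{Alon}, and there are sufficient conditions and
necessary conditions for families of excluded induced subgraphs
\cite{AS06,AF,GSpoly}.

{\it Cuts and Colorings:} The oldest polynomial testers are those of
Goldreich, Goldwasser and Ron \cite{GGR} for maximum cuts and colorability.
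Their method remains polynomial when the number of colors is exponential.
Fiat and Ron \cite{FR} exploited this: they estimated the distance from several
hereditary properties by covering them with generalized colorability
properties.

\medskip

We show that cuts and colorings account for all polynomial testability. Every
test that looks at $q$ nodes can be replaced, with polynomial loss, by the
computation of two generalized maximum cuts (Theorems~\ref{thm:energy} and
\ref{thm:char}). For a hereditary property, the sample size in the removal
lemma is polynomially equivalent to the {\it logarithm} of the size of the
smallest system of coloring problems that approximates the property from
within (Theorem~\ref{thm:hered}). Thus the covering method of Fiat and Ron is
complete. Both results hold at every rate of growth, not only in the
polynomial range.

Several consequences follow. A polynomial test can be simulated from
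$n\cdot\poly(1/\eps)$ random entries of the adjacency matrix. A polynomial
removal lemma implies local repair with polynomially many queries, and
polynomial removal lemmas are preserved by Boolean operations on edge sets. We
also determine how one-sided and two-sided polynomial testability are related
for hereditary properties.

The implications from colorings to testability are essentially known
\cite{GGR,FR}; the new results are the converses. The closest earlier work on
these is that of Hoppen, Kohayakawa, Lang, Lefmann and Stagni \cite{HKLLS}, who
map each member of a monotone property approximately into a graph of bounded
size. Fox and Zhao \cite{FZ} studied how large such a target must be. There the
target depends on the graph being mapped, and listing all possible targets
costs a further exponential. Example~\ref{ex:list} shows that bounding each
target separately cannot characterize polynomial testability. Recently
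Carenini, Seth and Yoshida \cite{CSY} characterized one-sided testability by
container statements for the graphs that are far from the property, and
Carenini and Seth \cite{CS} proved that testing implies distance estimation
with polynomial loss. We use neither result.

Our main tool is a regularity lemma adapted to a given test. Its elementary
steps are familiar. They are the additive update of Frieze and Kannan
\cite{FK}, in the form given by Trevisan, Tulsiani and Vadhan \cite{TTV}, and
the multiplicative weights update \cite{AHK}. We allow distinguishers that
depend on the current approximation, an idea that appears in \cite{DKRRY}, and
in work of Dwork and Tankala \cite{DT} on testing Boolean functions. The point
here is that all steps decrease a single function, which is the energy of a
spin system with pair interactions. Moreover, the resulting reduced graph,
nodeweights included, is specified by polynomially many bits.

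Section~\ref{sec:results} contains the definitions and the statements of the
results. Section~\ref{sec:sampling} treats the sampling of ground state
energies, and Section~\ref{sec:reg} the regularity lemma. We apply them to
arbitrary parameters and properties in Section~\ref{sec:testing}, and to
hereditary properties in Section~\ref{sec:hered}. Section~\ref{sec:remarks}
gives examples and open questions. The proof of the sampling lemma, which
follows known lines, is in the appendix.

\section{Tests, Energies and Colorings}\label{sec:results}

\subsection{Notation}

Graphs are simple unless they are called weighted. A graph $G$ on a set $V$ of
$n$ nodes is identified with its adjacency function $G:V^2\to\{0,1\}$, which
vanishes on the diagonal. For graphs on $V$ we put
\[
d_1(G,G')=\frac1{n^2}\sum_{u,v\in V}|G(u,v)-G'(u,v)|.
\]
A {\it property} $\PP$ is a class of graphs closed under isomorphism, and
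$d_1(G,\PP)$ is the infimum of $d_1(G,G')$ over the graphs $G'\in\PP$ on $V$.
The graph $G$ is {\it $\eps$-close} to $\PP$ if $d_1(G,\PP)\le\eps$, and
{\it $\eps$-far} otherwise. As in \cite{BCLSV1}, $\RG(q,G)$ is the subgraph
induced by a uniformly random set of $q$ nodes.

We always take $0<\eps\le1/2$. In statements and proofs, $\poly(x,y,\dots)$
stands for $(2xy\cdots)^C$ with an absolute constant $C$.

\subsection{Tests}

A {\it test} with {\it sample size} $q\ge2$ is a function $T$ from the graphs
on $q$ nodes to $[0,1]$ that is invariant under isomorphism. Its
{\it acceptance probability} on a graph with at least $q$ nodes is
\[
\acc_T(G)=\E\,T(\RG(q,G)).
\]

\begin{definition}
(a) A graph parameter $f$ with values in $[0,1]$ is {\it polynomially
testable} if there is a $c$ such that for every $\eps$ there is a test $T$ with
sample size $q\le\eps^{-c}$ satisfying
\[
\Prob\bigl(|T(\RG(q,G))-f(G)|>\eps\bigr)\le\eps
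\]
for all graphs $G$ with at least $q$ nodes.

(b) An {\it $\eps$-tester} for a property $\PP$ on $n$ nodes is a test with
$\acc_T(G)\ge2/3$ for the $n$-node graphs in $\PP$, and $\acc_T(G)\le1/3$ for
those that are $\eps$-far from $\PP$. The property is {\it polynomially
testable} if there is a $c$ such that for all $\eps$ and all $n\ge\eps^{-c}$ it
has an $\eps$-tester on $n$ nodes with sample size at most $\eps^{-c}$.
\end{definition}

Part (a) is \cite[Definition 2.11]{BCLSV1} with a polynomial bound. In (b),
adaptive edge queries lead to the same class of properties \cite{GT}.

\subsection{Ground State Energies}

A {\it coupling} with $K$ {\it spins} is a pair $J=(J^0,J^1)$ of real
symmetric $K\times K$ matrices. The first acts on nonadjacent pairs and the
second on adjacent pairs. The {\it energy} of a map $\sigma:V\to[K]$ and the
{\it ground state energy} are
\[
\EE_\sigma(G,J)=\frac1{n^2}\sum_{u,v\in V}J^{G(u,v)}(\sigma(u),\sigma(v)),
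\qquad
\EE(G,J)=\min_\sigma\EE_\sigma(G,J).
\]
For example, take $K=2$, $J^0=0$ and $J^1(i,j)=-\mathbf 1_{i\ne j}$. Then
$-n^2\EE(G,J)/2$ is the size of the maximum cut. The {\it complexity} of $J$ is
\[
|J|=\max\{1,\ \log_2K,\ \|J^0\|_\infty,\ \|J^1\|_\infty\},
\]
where $\|\cdot\|_\infty$ is the largest absolute value of an entry. Note that
the number of spins enters through its logarithm.

\subsection{Patterns}

A {\it pattern} with $K$ {\it colors} is a symmetric $K\times K$ matrix $M$
with entries in $\{0,1,*\}$. A graph $G$ is {\it $M$-colorable} if there is a
map $\sigma:V\to[K]$ such that
\[
M(\sigma(u),\sigma(v))\in\{G(u,v),*\}\qquad\text{for all }u\ne v.
\]
These are the matrix partitions of \cite{FHKM}. Ordinary $K$-colorability has
$0$ on the diagonal and $*$ elsewhere. For a family $\MM$ of patterns,
{\it $\MM$-colorable} means $M$-colorable for some $M\in\MM$.

Let $\PP$ be {\it hereditary}, that is, closed under deleting nodes. We always
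assume that such a property contains arbitrarily large graphs. A pattern $M$ is
{\it safe} for $\PP$ if every $M$-colorable graph belongs to $\PP$. We attach
two functions to $\PP$.

\begin{definition}
(a) Let $q_\PP(\eps)$ be the least $q\ge2$ such that
$\Prob(\RG(q,G)\in\PP)\le1/3$ for every graph $G$ that has at least $q$ nodes
and is $\eps$-far from $\PP$.

(b) Let $b_\PP(\eps)$ be the least integer $b\ge1$ for which there is a family
$\MM$ of at most $2^b$ safe patterns, each with at most $2^b$ colors, such that
every graph in $\PP$ with at least $b$ nodes is $\eps$-close to being
$\MM$-colorable.
\end{definition}

The theorem of Alon and Shapira \cite{AS} says that $q_\PP(\eps)$ is finite.
Following \cite{GSsurvey}, we say that $\PP$ has a {\it polynomial removal
lemma} if $q_\PP(\eps)\le\eps^{-c}$ for some $c$ and all $\eps$.

\subsection{Main Results}

\subsubsection{Tests Versus Energies}

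Our first theorem says that tests and ground state energies simulate each
other with polynomial loss.

\begin{theorem}\label{thm:energy}
{\rm (a)} For every test $T$ with sample size $q$ and every $\eps$ there are
couplings $J,J'$ of complexity at most $\poly(q,1/\eps)$ such that
\[
\bigl|\acc_T(G)-\bigl(\EE(G,J)-\EE(G,J')\bigr)\bigr|\le\eps
\]
for all graphs $G$ with at least $q^2/\eps$ nodes.

{\rm (b)} For every coupling $J$, every graph $G$ on $n$ nodes and every $m$
with $\poly(|J|,1/\eps)\le m\le n$,
\[
\E\bigl|\EE(\RG(m,G),J)-\EE(G,J)\bigr|\le\eps.
\]
\end{theorem}

This yields the following characterization.

\begin{theorem}\label{thm:char}
{\rm (a)} A graph parameter $f$ with values in $[0,1]$ is polynomially testable
if and only if there is a $c$ such that for every $\eps$ there are couplings
$J,J'$ of complexity at most $\eps^{-c}$ with
\[
\bigl|f(G)-\bigl(\EE(G,J)-\EE(G,J')\bigr)\bigr|\le\eps
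\]
for all graphs $G$ with at least $\eps^{-c}$ nodes.

{\rm (b)} A property $\PP$ is polynomially testable if and only if there is a
$c$ such that for every $\eps$ and $n\ge\eps^{-c}$ there are couplings $J,J'$
of complexity at most $\eps^{-c}$ such that, for graphs on $n$ nodes,
\[
\EE(G,J)-\EE(G,J')\
\begin{cases}
\ge1&\text{if $G\in\PP$,}\\
\le-1&\text{if $G$ is $\eps$-far from $\PP$.}
\end{cases}
\]
\end{theorem}

An energy looks at one pair at a time. So a test can be carried out from data
much too sparse to contain all the pairs among any $q$ nodes.

\begin{corollary}\label{cor:entries}
Let $T$ be a test with sample size $q$, and let $G$ have $n\ge q^2/\eps$ nodes.
Then $\acc_T(G)$ can be estimated with expected error at most $2\eps$ from the
positions and values of $n\cdot\poly(q,1/\eps)$ independent uniformly random
entries of the adjacency matrix of $G$.
\end{corollary}

\subsubsection{Removal Lemmas Versus Colorings}

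The function $q_\PP$ is about all the graphs that are far from $\PP$. The
function $b_\PP$ is about the members of $\PP$, and involves no sampling. Our
second main theorem says that they determine each other up to a polynomial.

\begin{theorem}\label{thm:hered}
For every hereditary property $\PP$ and every $\eps$,
\[
b_\PP(2\eps)\le\poly(q_\PP(\eps),1/\eps)
\qquad\text{and}\qquad
q_\PP(2\eps)\le\poly(b_\PP(\eps),1/\eps).
\]
In particular, $\PP$ has a polynomial removal lemma if and only if
$b_\PP(\eps)\le\eps^{-c}$ for some $c$ and all $\eps$.
\end{theorem}

The statement is simplest for {\it monotone} properties, which are closed under
deleting nodes and edges. There it becomes an approximate duality between
excluded subgraphs and homomorphisms into one graph.

\begin{corollary}\label{cor:monotone}
Let $\PP$ be monotone, closed under disjoint unions, and not the class of all
graphs. Then $\PP$ has a polynomial removal lemma if and only if there is a $c$
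such that for every $\eps$ there is a graph $U$ with at most $2^{\eps^{-c}}$
nodes for which
\begin{itemize}
\item[\rm (i)] every graph with a homomorphism into $U$ is in $\PP$, and
\item[\rm (ii)] every graph in $\PP$ with at least $\eps^{-c}$ nodes is
$\eps$-close to having a homomorphism into $U$.
\end{itemize}
\end{corollary}

\subsubsection{Repair, Closure and Two-Sided Error}

Austin and Tao \cite{AT} proved, without explicit bounds, that hereditary graph
properties can be repaired locally. We show that this is only polynomially
harder than testing.

\begin{corollary}\label{cor:repair}
Let $\PP$ be hereditary. There are $k\le\poly(q_\PP(\eps),1/\eps)$ and a
randomized procedure that, given a graph $G$ with at least $k$ nodes, samples a
set $S$ of at most $k$ nodes and defines a graph $G'$ on $V(G)$ such that
\begin{itemize}
\item[\rm (i)] $G'(u,v)$ depends on $G$ only through the subgraph induced by
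$S\cup\{u,v\}$;
\item[\rm (ii)] $G'\in\PP$ for every outcome;
\item[\rm (iii)] $\E\,d_1(G,G')\le d_1(G,\PP)+3\eps$.
\end{itemize}
\end{corollary}

\begin{corollary}\label{cor:boolean}
Let $\PP_1,\dots,\PP_t$ be hereditary properties with polynomial removal
lemmas, and let $g:\{0,1\}^t\to\{0,1\}$. Let $\PP$ consist of the graphs of the
form $G(u,v)=g(G_1(u,v),\dots,G_t(u,v))$ for $u\ne v$, with $G_i\in\PP_i$. Then
$\PP$ has a polynomial removal lemma.
\end{corollary}

For instance, chordal graphs have a polynomial removal lemma \cite{dJV}, and
hence so do intersections of $t$ chordal graphs.

A hereditary property may have polynomial testers on large graphs and no
polynomial removal lemma \cite{GSTuran}. The next statement locates the
difference. Let $\PP^\circ\subseteq\PP$ be the hereditary property of being
colorable by some pattern that is safe for $\PP$. By Ramsey's theorem it
contains all complete graphs or all edgeless graphs.

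\begin{corollary}\label{cor:twosided}
For a hereditary property $\PP$ the following are equivalent:

{\rm (a)} there is a $c$ such that for every $\eps$ and all sufficiently large
$n$, the property $\PP$ has an $\eps$-tester on $n$ nodes with sample size at
most $\eps^{-c}$;

{\rm (b)} $\PP^\circ$ has a polynomial removal lemma.
\end{corollary}

\section{Sampling}\label{sec:sampling}

We use a standard consequence of Hoeffding's lemma. If each of $Z_1,\dots,Z_N$
is an average of $s$ independent variables with values in $[0,1]$, then
\begin{equation}\label{eq:max}
\E\max_i|Z_i-\E Z_i|\le\sqrt{\ln(2N)/s}.
\end{equation}
No independence between different $Z_i$ is needed.

The next lemma is proved by the greedy method of \cite{GGR}; see also
\cite{FR}. We need both of its parts with a polylogarithmic dependence on $K$,
so we give the proof in the appendix.

\begin{lemma}\label{lem:sample}
Let $K\ge2$. Let $J_1,\dots,J_K$ be couplings with at most $K$ spins each and
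with entries in $[0,1]$, and put $\EE(G)=\min_l\EE(G,J_l)$. There is a
$k\le\poly(\log_2K,1/\eps)$ such that the following hold for all graphs $G$
with $n\ge k$ nodes.

{\rm (i)} If $k\le m\le n$, then $\E|\EE(\RG(m,G))-\EE(G)|\le\eps$.

{\rm (ii)} There is a randomized procedure that samples at most $k$ nodes,
selects an index $l$ from the adjacencies among them, and then selects the spin
$\sigma(v)$ of each node $v$ using in addition only the adjacencies between $v$
and the sample, such that $\E\,\EE_\sigma(G,J_l)\le\EE(G)+\eps$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:energy} (b)]
Add $|J|$ to all entries of $J$ and divide them by $2|J|$. Then apply
Lemma~\ref{lem:sample} (i) with error $\eps/(2|J|)$.
\end{proof}

\section{Regular Partitions for a Test}\label{sec:reg}

Throughout this section $T$ is a fixed test with sample size $q$.

\subsection{A Counting Lemma}

Let $W$ be a weighted graph whose nodeweights form a probability distribution
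and whose edgeweights, loops included, lie in $[0,1]$. Choose nodes
$x_1,\dots,x_q$ independently according to the nodeweights. Choose independent
uniform variables $Y_{rs}\in[0,1]$ for $1\le r<s\le q$, and join $r$ to $s$ if
$Y_{rs}<W(x_r,x_s)$. We denote the expectation of $T$ on this random graph by
$p(W)$. A symmetric function on $V^2$, and in particular a simple graph, is
given uniform nodeweights. Since the $x_r$ are distinct with probability at
least $1-q^2/(2n)$,
\begin{equation}\label{eq:replace}
|p(G)-\acc_T(G)|\le\frac{q^2}{2n}.
\end{equation}

A {\it model} is such a weighted graph $H=(\mu,B)$ with positive nodeweights
$\mu$ and edgeweights $B$. For $z\in V(H)^{q-1}$ and $i\in V(H)$, let $h_z(i)$
be the conditional expectation of $T$ in the above experiment on $H$, given
$x_1=i$ and $(x_2,\dots,x_q)=z$.

For a map $\sigma$ on $V$ and a matrix $A$ we write
$A^\sigma(u,v)=A(\sigma(u),\sigma(v))$. We let $\nu_\sigma$ be the distribution
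of $\sigma(v)$ for a uniform $v\in V$. Finally, $\mu(h)=\sum_i\mu(i)h(i)$, and
for functions on $V^2$,
\[
\langle X,X'\rangle=\frac1{n^2}\sum_{u,v}X(u,v)X'(u,v),
\qquad \|X\|_2^2=\langle X,X\rangle.
\]

The usual counting lemma compares two graphs on all cuts. We compare them on
colorings of one exponentially large matrix that depends on $T$. In exchange,
the loss is only $q^2$.

\begin{lemma}\label{lem:count}
Let $L=2^{q^2}$. There is a symmetric $L\times L$ matrix $\Gamma$ with entries
in $[-1,1]$ such that for every graph $G$, model $H=(\mu,B)$ and map
$\sigma:V\to V(H)$,
\[
|p(G)-p(H)|\le
q^2\max_{\tau:V\to[L]}\bigl|\langle G-B^\sigma,\Gamma^\tau\rangle\bigr|
+q\max_z\bigl|\nu_\sigma(h_z)-\mu(h_z)\bigr|.
\]
\end{lemma}

\begin{proof}
Consider triples $(F,\alpha,\beta)$, where $F$ is a graph on $\{3,\dots,q\}$
and $\alpha,\beta\subseteq\{3,\dots,q\}$. Extend $F$ by joining node $1$ to
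$\alpha$ and node $2$ to $\beta$. Let $\Delta(F,\alpha,\beta)$ be the change in
$T$ when the edge $12$ is then added. There are fewer than $L$ triples. Define
\[
\Gamma\bigl((F,\alpha,\beta),(F',\alpha',\beta')\bigr)
=\tfrac12\Delta(F,\alpha,\beta')+\tfrac12\Delta(F',\alpha',\beta),
\]
and pad this matrix with zeros to size $L$.

We pass from $p(B^\sigma)$ to $p(G)$ in $\binom q2$ steps. In each step, one
more pair $rs$ is decided according to $G$ instead of $B^\sigma$. Consider one
step. As $T$ is invariant under relabeling, we may call the pair $12$.
Condition on $x_3,\dots,x_q$ and on all $Y_{rs}$ except $Y_{12}$. The graph $F$
on $\{3,\dots,q\}$ is now fixed. The neighborhoods of $1$ and $2$ in this set
are functions $\alpha(x_1)$ and $\beta(x_2)$. So the conditional expectation of
$T$ changes by
\[
\frac1{n^2}\sum_{u,v}(G-B^\sigma)(u,v)\,\Delta(F,\alpha(u),\beta(v))
=\langle G-B^\sigma,\Gamma^\tau\rangle,
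\]
where $\tau(v)=(F,\alpha(v),\beta(v))$ and we used the symmetry of
$G-B^\sigma$. This bounds $|p(G)-p(B^\sigma)|$ by the first term.

Next, $p(B^\sigma)$ is the value of $p$ on the weighted graph $(\nu_\sigma,B)$.
Change the distributions of $x_1,\dots,x_q$ from $\nu_\sigma$ to $\mu$ one at a
time. Each change is an average of numbers $\mu(h_z)-\nu_\sigma(h_z)$, which
gives the second term.
\end{proof}

\subsection{Regular Pairs}\label{sec:regpairs}

For hereditary properties we shall derive a pattern from a model, by a
procedure over which we have no quantitative control. The model must then
predict how well this pattern fits the graph. We prepare for this as follows.

Suppose that an {\it auxiliary coupling} $J_H$, with spin set $V(H)$ and
entries in $[0,1]$, has been assigned to every model $H=(\mu,B)$. The
assignment is arbitrary. Put
\[
\Psi_H=J_H^1-J_H^0,\qquad
Q_H(i,j)=J_H^0(i,j)+B(i,j)\Psi_H(i,j)\in[0,1].
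\]
The energy predicted by the model is
\[
e(H)=\sum_{i,j}\mu(i)\mu(j)Q_H(i,j).
\]
Let $\FF_H$ consist of the functions $h_z$ and the rows of $Q_H$. These are at
most $2|V(H)|^q$ functions from $V(H)$ to $[0,1]$. Fix also a number
$0<\eta\le1/2$.

\begin{definition}
Let $G$ be a graph on $V$. A pair $(H,\sigma)$, where $H=(\mu,B)$ is a model
and $\sigma:V\to V(H)$, is {\it regular} for $G$ if
\begin{itemize}
\item[(R1)] $|\langle G-B^\sigma,\Gamma^\tau\rangle|\le\eta$ for all
$\tau:V\to[L]$;
\item[(R2)] $|\langle G-B^\sigma,\Psi_H^\sigma\rangle|\le\eta$;
\item[(R3)] $|\nu_\sigma(h)-\mu(h)|\le\eta$ for all $h\in\FF_H$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:predict}
If $(H,\sigma)$ is regular for $G$, then
\[
|p(G)-p(H)|\le2q^2\eta
\qquad\text{and}\qquad
|\EE_\sigma(G,J_H)-e(H)|\le3\eta.
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{lem:count}. For the second, write
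\[
\EE_\sigma(G,J_H)=\sum_{i,j}\nu_\sigma(i)\nu_\sigma(j)Q_H(i,j)
+\langle G-B^\sigma,\Psi_H^\sigma\rangle.
\]
The last term is at most $\eta$ in absolute value by (R2). By (R3), replacing
one factor $\nu_\sigma$ by $\mu$ changes the sum by at most $\eta$, and so does
replacing the other.
\end{proof}

\subsection{A Tree of Models}

Fix an integer $\ell\ge1$. We build a rooted tree whose vertices are labeled by
models. It depends on $T$, $\eta$, $\ell$ and the auxiliary couplings, but not
on any graph $G$. Equal models at different vertices of the tree are regarded
as different. Let $[x]_0^1$ denote the point of $[0,1]$ nearest to $x$.

The root has node set $[\ell]$, uniform nodeweights and zero edgeweights. For
each sign $\theta=\pm1$, a model $H=(\mu,B)$ has the following children
$(\mu',B')$.
\begin{itemize}
\item[(C1)] One child has node set $V(H)\times[L]$, with
\[
\mu'(i,r)=\mu(i)/L,\qquad
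B'((i,r),(j,s))=\bigl[B(i,j)+\theta\eta\Gamma(r,s)\bigr]_0^1.
\]
\item[(C2)] One child has node set $V(H)$, with $\mu'=\mu$ and
$B'=[B+\theta\eta\Psi_H]_0^1$.
\item[(C3)] For each $h\in\FF_H$, one child has node set $V(H)$, with $B'=B$
and $\mu'(i)=\mu(i)e^{\theta\eta h(i)}/\mu(e^{\theta\eta h})$.
\end{itemize}
Thus every node of every model in the tree has a {\it first coordinate} in
$[\ell]$. Put
\[
\kappa=\frac{\eta^2}{2q^2},\qquad
\lambda=\frac{\kappa\eta^2}4,\qquad
D=\frac{1+\ln\ell}\lambda,
\]
and let $\HH$ be the set of models of depth at most $D$.

\begin{lemma}\label{lem:size}
The numbers $\ln|\HH|$, $\ln|V(H)|$ and $\ln(1/\mu(i))$, for $H=(\mu,B)\in\HH$
and $i\in V(H)$, are at most $\poly(q,1/\eta,\ell)$.
\end{lemma}

\begin{proof}
We have $D=8q^2\eta^{-4}(1+\ln\ell)$. A model in $\HH$ has at most
$K=\ell L^D$ nodes, and so at most $4+4K^q$ children. Hence
$|\HH|\le(5+4K^q)^D$. Passing to a child increases $\max_i\ln(1/\mu(i))$ by at
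most $\max\{\ln L,\eta\}\le q^2$.
\end{proof}

\subsection{Regular Pairs as Ground States}

For a model $H=(\mu,B)$ in the tree and a map $\sigma:V\to V(H)$, define
\begin{equation}\label{eq:Lambda}
\Lambda_G(H,\sigma)=\|G-B^\sigma\|_2^2
+\frac\kappa n\sum_{v\in V}\ln\frac1{\mu(\sigma(v))}
+\lambda\,\depth(H).
\end{equation}
The three terms are nonnegative. They charge for the error of the
approximation, for describing $\sigma$ given $H$, and for describing $H$.

\begin{lemma}\label{lem:improve}
If $(H,\sigma)$ is not regular for $G$, then there are a child $H'$ of $H$ and
a map $\sigma':V\to V(H')$, with the same first coordinate as $\sigma$, such
that
\[
\Lambda_G(H',\sigma')<\Lambda_G(H,\sigma)-\lambda.
\]
\end{lemma}

\begin{proof}
The last term of \eqref{eq:Lambda} grows by $\lambda$. So we must decrease the
sum of the first two by more than $2\lambda=\kappa\eta^2/2$. Note that
$2\lambda\le\eta^2/2$.

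Suppose that $X:V^2\to[-1,1]$ and $\theta\langle G-B^\sigma,X\rangle>\eta$.
Truncation to $[0,1]$ does not increase the distance from $G$, so
\begin{equation}\label{eq:FK}
\bigl\|G-[B^\sigma+\theta\eta X]_0^1\bigr\|_2^2
\le\|G-B^\sigma-\theta\eta X\|_2^2
<\|G-B^\sigma\|_2^2-\eta^2.
\end{equation}

If (R1) fails for $\tau$, take the child (C1) with the appropriate sign, and
$\sigma'=(\sigma,\tau)$. By \eqref{eq:FK} with $X=\Gamma^\tau$, the first term
drops by more than $\eta^2$. The second grows by $\kappa\ln L\le\eta^2/2$.

If (R2) fails, take the child (C2) with the appropriate sign, and
$\sigma'=\sigma$. The first term drops by more than $\eta^2$, and the second is
unchanged.

If (R3) fails, choose $h\in\FF_H$ and $\theta$ with
$\theta(\nu_\sigma(h)-\mu(h))>\eta$. Take the corresponding child (C3), and
$\sigma'=\sigma$. The first term is unchanged. By Hoeffding's lemma,
$\ln\mu(e^{\theta\eta h})\le\theta\eta\mu(h)+\eta^2/2$. So the second term
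changes by
\[
\kappa\bigl(\ln\mu(e^{\theta\eta h})-\theta\eta\,\nu_\sigma(h)\bigr)
<\kappa\bigl(\eta^2/2-\eta^2\bigr)=-2\lambda.\qedhere
\]
\end{proof}

\begin{theorem}[Regularity lemma with a short list]\label{thm:reg}
For every graph $G$ and every map $\sigma_0:V\to[\ell]$ there is a regular pair
$(H,\sigma)$ such that $H\in\HH$ and the first coordinate of $\sigma$ is
$\sigma_0$.
\end{theorem}

\begin{proof}
Start with the root and $\sigma_0$, where $\Lambda_G\le1+\ln\ell$. Apply
Lemma~\ref{lem:improve} as long as the pair is not regular. Since
$\Lambda_G\ge0$, the process ends. At the end
$\lambda\,\depth(H)\le\Lambda_G(H,\sigma)\le1+\ln\ell$.
\end{proof}

\section{Parameter Testing}\label{sec:testing}

\subsection{Proof of Theorem~\ref{thm:energy} (a)}

Use Section~\ref{sec:reg} with $\ell=1$, $\eta=\eps/(4q^2)$ and zero auxiliary
couplings. The idea is to perturb $\Lambda_G$ by a multiple of $p(H)$ so small
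that the minimizer stays regular. For $t=0,1$ let
\[
E_t(G)=\min_{H\in\HH}\ \min_{\sigma:V\to V(H)}
\bigl(\Lambda_G(H,\sigma)+t\lambda\,p(H)\bigr),
\]
and let $(H_t,\sigma_t)$ attain the minimum. The root shows that $E_0(G)\le1$.
Inserting each minimizer into the other problem gives
\begin{equation}\label{eq:sandwich}
E_0(G)+\lambda\,p(H_1)\le E_1(G)\le E_0(G)+\lambda\,p(H_0).
\end{equation}
In particular, $\Lambda_G(H_t,\sigma_t)\le E_0(G)+\lambda$ for $t=0,1$.

Both pairs $(H_t,\sigma_t)$ are regular. Otherwise Lemma~\ref{lem:improve}
would give a pair $(H',\sigma')$ with $\Lambda_G(H',\sigma')<E_0(G)\le1$. Then
$H'$ has depth less than $1/\lambda=D$, so it belongs to $\HH$, contrary to the
definition of $E_0(G)$. Now \eqref{eq:sandwich}, Lemma~\ref{lem:predict} and
\eqref{eq:replace} give, for $n\ge q^2/\eps$,
\begin{equation}\label{eq:diff}
\Bigl|\frac{E_1(G)-E_0(G)}\lambda-\acc_T(G)\Bigr|
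\le2q^2\eta+\frac{q^2}{2n}\le\eps.
\end{equation}

It remains to write $E_t$ as a ground state energy. The spins are the pairs
$(H,i)$ with $H\in\HH$ and $i\in V(H)$. For two spins of the same model
$H=(\mu,B)$ and $x\in\{0,1\}$, put
\[
J_t^x\bigl((H,i),(H,j)\bigr)=(x-B(i,j))^2
+\frac\kappa2\ln\frac1{\mu(i)\mu(j)}+\lambda\,\depth(H)+t\lambda\,p(H).
\]
By Lemma~\ref{lem:size}, these entries lie in $[0,A]$ for some
$A\le\poly(q,1/\eps)$. Set all entries between spins of different models equal
to $2A$. A spin assignment that uses a single model has energy
$\Lambda_G(H,\sigma)+t\lambda p(H)$.

We claim that some ground state uses a single model. Take any assignment. Let
$H$ be its most frequent model, used on a set $S$ of $(1-\rho)n$ nodes. Two
independent uniform nodes use the same model with probability at most $1-\rho$.
Hence the pairs outside $S\times S$ contribute at least $2A\rho$ to the energy.
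Now give the nodes outside $S$ arbitrary spins of $H$. The same pairs then
contribute at most $A(1-(1-\rho)^2)\le2A\rho$, which proves the claim.

Thus $E_t(G)=\EE(G,J_t)$. The couplings $J=J_1/\lambda$ and $J'=J_0/\lambda$
have complexity at most $\poly(q,1/\eps)$ by Lemma~\ref{lem:size}, and they
satisfy the required bound by \eqref{eq:diff}. \qed

\subsection{Proofs of Theorem~\ref{thm:char} and Corollary~\ref{cor:entries}}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
(a) If $T$ estimates $f$ with error $\eps/3$, then
$|\acc_T(G)-f(G)|\le2\eps/3$. Theorem~\ref{thm:energy} (a), with error
$\eps/3$, gives the couplings.

Conversely, take $J,J'$ that approximate $f$ within $\eps^2/3$. Let
$T(F)=[\EE(F,J)-\EE(F,J')]_0^1$ on graphs with $m$ nodes. For a sufficiently
large $m$, polynomial in $1/\eps$, Theorem~\ref{thm:energy} (b) gives
$\E|T(\RG(m,G))-f(G)|\le\eps^2$ for all $G$ with at least $m$ nodes. Markov's
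inequality finishes the proof.

(b) Apply Theorem~\ref{thm:energy} (a) to an $\eps$-tester, with error $1/12$.
The difference of the two energies is at least $7/12$ on $\PP$, and at most
$5/12$ on the $\eps$-far graphs. Subtract $1/2$ from all entries of $J$, and
then multiply both couplings by $12$.

Conversely, let the test accept a sample $F$ when $\EE(F,J)>\EE(F,J')$. Choose
the sample size by Theorem~\ref{thm:energy} (b) with error $1/6$. By Markov's
inequality, the test errs with probability at most $1/3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entries}]
Let $J$ be one of the couplings in Theorem~\ref{thm:energy} (a), and let $K$ be
its number of spins. For each of the $K^n$ maps $\sigma$, estimate
$\EE_\sigma(G,J)$ by the average over $s$ random entries. By \eqref{eq:max},
the least of these estimates differs from $\EE(G,J)$ by at most
$2|J|\sqrt{\ln(2K^n)/s}$ in expectation. This is at most $\eps/2$ for
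$s=n\cdot\poly(q,1/\eps)$.
\end{proof}

\section{Hereditary Properties}\label{sec:hered}

In this section $\PP$ is hereditary. For $x\in[0,1]$ put
\[
\cost(0,x)=x,\qquad\cost(1,x)=1-x,\qquad\cost(*,x)=0.
\]

\subsection{From Models to Safe Patterns}

We first show that if large graphs resembling a model are close to $\PP$, then
the model is close to a safe pattern {\it on the same set of nodes}. Such
patterns are a standard tool for hereditary properties \cite{BT,AlSt}. The
proof uses Szemer\'edi's lemma, but its bounds do not enter the conclusion.

Recall that the cut distance of two functions on $V^2$ is
\[
d_\square(W,W')=\max_{S,S'\subseteq V}
|\langle W-W',\mathbf 1_{S\times S'}\rangle|.
\]
Call a pair of disjoint node sets $U,U'$ with edge density $d$
{\it $\xi$-regular} if
\[
\bigl|e(X,X')-d|X||X'|\bigr|\le\xi|U||U'|
\qquad\text{for all }X\subseteq U,\ X'\subseteq U',
\]
where $e(X,X')$ counts the edges between $X$ and $X'$. We use Szemer\'edi's
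lemma \cite{Szem} in the following form. For all $\xi>0$ and $K$ there is an
$m$ such that every partition of an $n$-node graph into $K$ classes has a
refinement into at most $m$ cells, in which the pairs of distinct cells that
are not $\xi$-regular satisfy $\sum|U||U'|\le\xi n^2$.

\begin{lemma}\label{lem:safe}
Let $H=(\mu,B)$ be a model. Suppose that along an infinite set of integers $n$
there are graphs $G_n$ on $[n]$ and maps $\sigma_n:[n]\to V(H)$ with
\[
\nu_{\sigma_n}\to\mu,\qquad d_\square(G_n,B^{\sigma_n})\to0,\qquad
d_1(G_n,\PP)\le\eps.
\]
Then there is a safe pattern $M$ with color set $V(H)$ such that
\begin{equation}\label{eq:fit}
\sum_{i\ne j}\mu(i)\mu(j)\,\cost(M(i,j),B(i,j))\le\eps.
\end{equation}
\end{lemma}

\begin{proof}
Fix an integer $t\ge3$ and put $\gamma=1/t$. We shall find a pattern $M$ on
$V(H)$ such that all $M$-colorable graphs with at most $t$ nodes are in $\PP$,
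and the sum in \eqref{eq:fit} is at most $\eps/(1-\gamma)+2\gamma$. There are
finitely many patterns on $V(H)$, so one of them serves for infinitely many
$t$. That pattern proves the lemma.

By Ramsey's theorem and averaging, there is a $c_t\in(0,1)$ such that in every
sufficiently large graph one of the following events has probability at least
$c_t$: that $t$ independent uniform nodes are distinct and form a clique, or
that they are distinct and form an independent set. Choose $\xi>0$ with
\begin{equation}\label{eq:xi}
t^2\xi<c_t^{\,t}\gamma^{t^2}
\qquad\text{and}\qquad
2|V(H)|^2\xi<\gamma\min_i\mu(i)^2.
\end{equation}
Let $m$ be given by Szemer\'edi's lemma for $\xi$ and $|V(H)|$, and let $n$ be
large. Write $\nu=\nu_{\sigma_n}$ and $V_i=\sigma_n^{-1}(i)$. Choose $F\in\PP$
with $d_1(F,G_n)\le\eps$, and apply Szemer\'edi's lemma to $F$ and the
partition $(V_i)$.

\smallskip

{\it Choosing representatives.} Pick a uniform node in each $V_i$,
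independently, and let $U_i$ be its cell. Call the choice good if all pairs
$(U_i,U_j)$ with $i\ne j$ are $\xi$-regular in $F$, and all $|U_i|\ge\xi n/m$.
A given pair fails with probability at most $\xi/(\nu(i)\nu(j))$. A given cell
is too small with probability at most $\xi/\nu(i)$. So by \eqref{eq:xi}, for
large $n$ the choice is good with probability at least $1-\gamma$.

Let $d_{ij}$ and $d'_{ij}$ be the densities of $F$ and $G_n$ between $U_i$ and
$U_j$. Then $\E|d_{ij}-d'_{ij}|$ is at most the fraction of $V_i\times V_j$ on
which the two graphs differ. Hence there is a good choice with
\[
\sum_{i\ne j}\nu(i)\nu(j)|d_{ij}-d'_{ij}|\le\frac\eps{1-\gamma}.
\]
Fix it. We have $|d'_{ij}-B(i,j)|\le(m/\xi)^2d_\square(G_n,B^{\sigma_n})$. So
for large $n$,
\begin{equation}\label{eq:dB}
\sum_{i\ne j}\mu(i)\mu(j)|d_{ij}-B(i,j)|\le\frac\eps{1-\gamma}+\gamma.
\end{equation}

{\it The pattern.} For $i\ne j$, let $M(i,j)$ be $0$ if $d_{ij}<\gamma$, be $1$
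if $d_{ij}>1-\gamma$, and be $*$ otherwise. Then
$\cost(M(i,j),B(i,j))\le\gamma+|d_{ij}-B(i,j)|$, and \eqref{eq:dB} gives the
promised bound. Let $M(i,i)=1$ if the clique alternative holds in $F[U_i]$, and
$M(i,i)=0$ otherwise.

\smallskip

{\it Embedding.} Let $R$ be a graph with at most $t$ nodes and an $M$-coloring
$\chi$. Map each node $w$ of $R$ to an independent uniform node
$x_w\in U_{\chi(w)}$. The indicator that this is an induced embedding into $F$
is a product of factors of two kinds.

For each color $i$ that is used, one factor says that the nodes of this color
have distinct images, forming a clique or an independent set according to
$M(i,i)$. These factors are independent, and each has expectation at least
$c_t$. For each pair $w,w'$ of different colors, one factor says that
$F(x_w,x_{w'})=R(w,w')$. Its expectation is at least $\gamma$, by the
definition of $M$.

Replace the factors of the second kind by their expectations, one at a time.
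When we treat the pair $w,w'$, no other factor involves both $x_w$ and
$x_{w'}$. So with the remaining nodes fixed, the product of the other factors
has the form $f(x_w)g(x_{w'})$ with $0\le f,g\le1$. By $\xi$-regularity, the
replacement changes the expectation of the product by at most $\xi$. The
probability of an induced embedding is therefore at least
$c_t^{\,t}\gamma^{t^2}-t^2\xi>0$. Thus $R$ is an induced subgraph of $F$, and
$R\in\PP$.
\end{proof}

\subsection{From Tests to Patterns}

\begin{prop}\label{prop:cover}
Let $T$ be a test with sample size $q$. Suppose that for infinitely many $n$,
every $n$-node graph $G$ that is $\eps$-far from $\PP$ has $\acc_T(G)\le2/5$.
Then there are $b\le\poly(q,1/\eps)$ and a family $\MM$ of at most $2^b$ safe
patterns, each with at most $2^b$ colors, such that every graph $G$ with at
least $10q^2$ nodes and $\acc_T(G)\ge3/5$ is $2\eps$-close to being
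$\MM$-colorable.
\end{prop}

\begin{proof}
Call a model $H=(\mu,B)$ {\it accepted} if $p(H)>2/5$. We first check that
Lemma~\ref{lem:safe} applies to every accepted model. Choose maps
$\sigma_n:[n]\to V(H)$ with $\nu_{\sigma_n}\to\mu$. Join distinct nodes $u,v$
independently with probability $B^{\sigma_n}(u,v)$. By
\cite[Lemma 4.3]{BCLSV1}, with positive probability this gives a graph $G_n$
with $d_\square(G_n,B^{\sigma_n})<4/\sqrt n$. For every $\tau$,
\[
|\langle G_n-B^{\sigma_n},\Gamma^\tau\rangle|
\le L^2d_\square(G_n,B^{\sigma_n}).
\]
So Lemma~\ref{lem:count} and \eqref{eq:replace} give $\acc_T(G_n)\to p(H)>2/5$.
Hence $d_1(G_n,\PP)\le\eps$ for infinitely many $n$.

For each accepted model $H$, fix a safe pattern $M_H$ satisfying
\eqref{eq:fit}, and define the auxiliary coupling
\[
J_H^x(i,j)=\mathbf 1_{i\ne j}\,\cost(M_H(i,j),x).
\]
Since the cost is affine in $x$, inequality \eqref{eq:fit} says that
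$e(H)\le\eps$. For the other models let $J_H=0$.

Now use Section~\ref{sec:reg} with these couplings, $\eta=\eps/(20q^2)$ and
$\ell=\lceil2/\eps\rceil$. Let $\MM$ consist of the patterns $M_H$ of the
accepted models in $\HH$. Lemma~\ref{lem:size} gives the bounds on its size.

Let $G$ be as in the statement. Choose $\sigma_0:V\to[\ell]$ with classes of
size at most $\lceil n/\ell\rceil$, and let $(H,\sigma)$ be the regular pair
given by Theorem~\ref{thm:reg}. By \eqref{eq:replace} and
Lemma~\ref{lem:predict},
\[
p(H)\ge\frac35-\frac1{20}-\frac\eps{10}\ge\frac12,
\]
so $H$ is accepted. By Lemma~\ref{lem:predict} again,
$\EE_\sigma(G,J_H)\le\eps+3\eta$. This bounds the fraction of ordered pairs
with $\sigma(u)\ne\sigma(v)$ that violate $M_H$. Pairs $u\ne v$ with
$\sigma(u)=\sigma(v)$ also have $\sigma_0(u)=\sigma_0(v)$, so their fraction is
at most $1/\ell$. Changing all violating pairs makes $G$ colorable by $M_H$, at
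distance at most $\eps+3\eta+1/\ell\le2\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hered}}

Let $T$ be the indicator of $\PP$ on graphs with $q_\PP(\eps)$ nodes. It
satisfies the hypothesis of Proposition~\ref{prop:cover}, and $\acc_T=1$ on
$\PP$. This proves the first inequality.

For the second, let $b=b_\PP(\eps)$, and let $\MM$ be a family as in the
definition of $b_\PP(\eps)$. To each $M\in\MM$ attach the coupling
$J_M^x(i,j)=\cost(M(i,j),x)$, and put $\EE(G)=\min_M\EE(G,J_M)$. The energy of
a coloring is the fraction of violating pairs, plus a contribution of at most
$1/n$ from the terms $u=v$. All $\MM$-colorable graphs are in $\PP$, and the
members of $\PP$ with at least $b$ nodes are $\eps$-close to them. So for
$n\ge b$,
\begin{equation}\label{eq:dist}
d_1(G,\PP)\le\EE(G)\le d_1(G,\PP)+\eps+\frac1n.
\end{equation}

Take $k$ from Lemma~\ref{lem:sample} with $K=2^b$ and error $\eps/6$, and let
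$m=\max\{k,b,\lceil2/\eps\rceil\}$. Let $G$ have at least $m$ nodes and be
$2\eps$-far from $\PP$. Then $\EE(G)>2\eps$. If $\RG(m,G)\in\PP$, then
$\EE(\RG(m,G))\le3\eps/2$ by \eqref{eq:dist}. By Lemma~\ref{lem:sample} (i) and
Markov's inequality, this has probability at most $1/3$. Hence
$q_\PP(2\eps)\le m\le\poly(b,1/\eps)$. \qed

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:monotone}]
Given $U$, take the pattern with $*$ on the edges of $U$ and $0$ elsewhere. It
shows that $b_\PP(\eps)\le\lceil\eps^{-c}\rceil$, and Theorem~\ref{thm:hered}
applies.

Conversely, let $\MM$ be a family as in the definition of $b=b_\PP(\eps)$. A
safe pattern has zero diagonal, since otherwise $\PP$ would contain all
complete graphs, and hence all graphs. For $M\in\MM$, let $U_M$ be the graph on
the colors of $M$ whose edges are the entries $1$ and $*$. A graph with a
homomorphism into $U_M$ is a subgraph of an $M$-colorable graph, so it is in
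$\PP$. Since $\PP$ is closed under disjoint unions, the disjoint union $U$ of
the graphs $U_M$ satisfies (i). It has at most $4^b$ nodes, and every
$\MM$-colorable graph maps into it. Theorem~\ref{thm:hered} bounds $b$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:repair}]
Take a family $\MM$ as in the definition of $b_\PP(2\eps)$, which is at most
$\poly(q_\PP(\eps),1/\eps)$. Apply Lemma~\ref{lem:sample} (ii), with error
$\eps/2$, to the couplings $J_M$. It selects a pattern $M$ and a coloring
$\sigma$. Obtain $G'$ by changing the pairs that violate $M$ under $\sigma$.
Then (i) holds by construction, and (ii) holds because $M$ is safe. Enlarge $k$
so that $k\ge b_\PP(2\eps)$ and $k\ge2/\eps$. By \eqref{eq:dist} with $2\eps$
in place of $\eps$,
\[
\E\,d_1(G,G')\le\EE(G)+\eps/2\le d_1(G,\PP)+3\eps.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:boolean}]
The property $\PP$ is hereditary. Read the symbols $0,1,*$ as the sets
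$\{0\},\{1\},\{0,1\}$. Given patterns $M_r$ safe for $\PP_r$, define a pattern
on the product of their color sets by
\[
M(i,j)=g\bigl(M_1(i_1,j_1)\times\dots\times M_t(i_t,j_t)\bigr).
\]
If $G$ is $M$-colorable, choose for each pair of nodes a preimage of $G(u,v)$
in the corresponding product set. This gives $M_r$-colorable graphs $G_r$ that
combine to $G$, so $M$ is safe for $\PP$. Conversely, every combination of
$M_r$-colorable graphs is $M$-colorable. The errors add up, so
$b_\PP(\eps)\le\sum_rb_{\PP_r}(\eps/t)$. Now apply Theorem~\ref{thm:hered} in
both directions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twosided}]
(a)$\Rightarrow$(b): Fix $\eps$, and let $T_n$ be an $\eps$-tester on $n$
nodes. By compactness there is an $n_0$ such that infinitely many $T_n$ have
the same sample size $q$ as $T=T_{n_0}$ and differ from it by at most $1/15$
everywhere. So $T$ satisfies the hypothesis of Proposition~\ref{prop:cover}.
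Every member of $\PP$ with at least $n_0$ nodes has $\acc_T\ge2/3$, as we see
by first sampling $n_0$ nodes.

Let $G\in\PP^\circ$ have $n\ge15q^2$ nodes, and color it by a safe pattern $M$.
Replace each node by $n_0$ copies. Let the copies of a node of color $i$ form a
clique if $M(i,i)=1$, and an independent set otherwise. The new graph is
$M$-colorable, so it is in $\PP$. With probability at least $1-q^2/n$, a sample
of $q$ of its nodes comes from distinct nodes of $G$. Hence
$\acc_T(G)\ge2/3-1/15=3/5$. A pattern that is safe for $\PP$ is safe for
$\PP^\circ$. So Proposition~\ref{prop:cover} gives
$b_{\PP^\circ}(2\eps)\le\poly(q,1/\eps)$, and Theorem~\ref{thm:hered} gives
(b).

(b)$\Rightarrow$(a): Let $T$ be the indicator of $\PP^\circ$ on graphs with
$q=q_{\PP^\circ}(\eps)$ nodes. A graph that is $\eps$-far from $\PP$ is
$\eps$-far from $\PP^\circ$, so it has $\acc_T\le1/3$. The function $b_\PP$ is
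finite, by \cite{AS} and Theorem~\ref{thm:hered}. So every sufficiently large
member of $\PP$ is $1/(3q^2)$-close to $\PP^\circ$. With probability at least
$2/3$ the sample contains none of the pairs to be changed, and then it lies in
$\PP^\circ$.
\end{proof}

\section{Concluding Remarks}\label{sec:remarks}

\subsection{The Number of Colors and the Number of Patterns}

Two examples show that the condition in Theorem~\ref{thm:hered} cannot be
simplified in the obvious ways. A {\it blow-up} here replaces nodes by
independent sets, possibly empty. Let $m\ge3$ and $\eps_m=(4m+2)^{-2}$.

We use two facts about the cycle $C_{2m+1}$. First, every blow-up of it is
$1/(2m+1)$-close to bipartite: delete the edges between the two consecutive
classes that have the fewest. Second, suppose that half the nodes of $G$ induce
a balanced blow-up of it. Then every graph within distance $\eps_m$ of $G$
contains a $C_{2m+1}$, since a random cycle through the classes contains at
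most $1/2$ changed pairs in expectation.

\begin{example}[Exponentially many colors are needed]\label{ex:colors}
Let $I_m$ be the bipartite graph on two copies of $\mathbb F_2^m$ in which $x$
and $y$ are adjacent if $x\cdot y=1$. Let $\PP$ consist of the bipartite graphs
and the blow-ups of the disjoint unions $I_m\cup C_{2m+1}$, $m\ge3$. The
blow-ups of a graph are the graphs colorable by its adjacency matrix. So the
first fact gives $b_\PP(\eps)=O(1/\eps)$, and $\PP$ has a polynomial removal
lemma.

Let $G$ be a large blow-up of $I_m\cup C_{2m+1}$, with half of its $n$ nodes
spread evenly over each of the two graphs. Suppose that $G'$ is within $\eps_m$
of $G$ and is colored by a safe pattern $M$, all of whose colors are used. Then
$G'$ contains a $C_{2m+1}$. For fixed $m$, the members of $\PP$ that contain
this cycle have a bounded number of distinct neighborhoods. So $M$ has no entry
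$*$, for otherwise we could add nodes to $G'$ with arbitrarily many distinct
neighborhoods. Its diagonal is zero, as $\PP$ contains no triangle. Hence nodes
of the same color have the same neighborhood in $G'$.

In $G$, the neighborhoods of nodes lying over distinct points of one side of
$I_m$ differ in $n/8$ places. If $M$ had at most $2^{m-1}$ colors, then at
least $n/8$ nodes would each lie in at least $n/16$ changed pairs. This is
impossible, since $1/128>\eps_m$. Thus $2^{\Omega(\eps_m^{-1/2})}$ colors are
needed.
\end{example}

\begin{example}[The patterns must be counted]\label{ex:list}
In the previous example, replace $I_m$ by an arbitrary bipartite graph with at
most $2^m$ nodes, and call the resulting property $\PP'$. Each member of $\PP'$
is still $\eps$-close to being colorable by a safe pattern with $2^{O(1/\eps)}$
colors.

Let $G$ be the disjoint union of a balanced blow-up of $C_{2m+1}$ on $n/2$
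nodes and a random bipartite graph of density $1/2$ with $n/4$ nodes on each
side. All induced subgraphs of $G$ with at most $2^m$ nodes are in $\PP'$. For
large $n$, with high probability the neighborhoods of any two nodes on one side
differ in $(1/8-o(1))n$ places. As before, a member of $\PP'$ within $\eps_m$
of $G$ would have a bounded number of distinct neighborhoods, which requires
too many changes. So $G$ is $\eps_m$-far from $\PP'$, and
$q_{\PP'}(\eps_m)>2^m$.
\end{example}

\subsection{Open Questions}

Like the theorems of \cite{BCLSV1,AFNS}, our results are structural
equivalences. They do not give a procedure that decides, from a list of
excluded subgraphs, whether the removal lemma is polynomial. They also give no
new bound for triangle removal. What they show is that this problem is
equivalent, up to polynomial factors, to estimating the logarithm of the size
of the smallest triangle-free graph into which all large triangle-free graphs
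map approximately.

The exponents in our polynomial bounds are large, and we have not tried to
reduce them. It would be interesting to know the best exponents in
Theorem~\ref{thm:hered}, and to find its analogue for uniform hypergraphs.
There one expects colorings of sets of nodes to be needed, and the obstacles to
local repair found in \cite{AT} suggest that the notion of a safe pattern must
be relaxed.

\section{Appendix: Proof of Lemma~\ref{lem:sample}}

By duplicating spins we may assume that all the couplings have spin set $[K]$.
Put
\[
\xi=\frac\eps{20},\qquad R=\Bigl\lceil\frac1\xi\Bigr\rceil,\qquad
s=\Bigl\lceil\frac{\ln(2K)}{\xi^2}\Bigr\rceil,\qquad
s'=\Bigl\lceil\frac{\ln(2K^{1+Rs})}{\xi^2}\Bigr\rceil,
\]
and let $k_0=Rs+2s'$ and $k=\lceil k_0^2/\xi\rceil$.

Let $\Omega=V\times[R]$. We evaluate $G$ on points of $\Omega$ through their
first coordinates. For $\rho:\Omega\to[K]$ and independent uniform
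$\omega,\omega'\in\Omega$, put
\[
\Phi_l(\rho)=\E\,J_l^{G(\omega,\omega')}(\rho(\omega),\rho(\omega')).
\]
We can {\it round} $\rho$ to $\sigma(v)=\rho(v,r_v)$, with independent uniform
$r_v\in[R]$. Only the terms $u=v$ are affected by this, so
\begin{equation}\label{eq:round}
|\E\,\EE_\sigma(G,J_l)-\Phi_l(\rho)|\le1/n\le\xi.
\end{equation}
In particular, $\Phi_l(\rho)\ge\EE(G)-\xi$ for all $l$ and $\rho$.

\medskip

{\it A small set of candidates.} Choose independent uniform points
$y_{tj}\in\Omega$ for $t\in[R]$ and $j\in[s]$. For each string
$w=(l,(c_{tj}))\in[K]^{1+Rs}$, let $\rho_w(v,t)$ be the least spin $c$ that
minimizes
\begin{equation}\label{eq:greedy}
\frac1s\sum_{j=1}^sJ_l^{G(v,y_{tj})}(c,c_{tj}).
\end{equation}
Put $\Phi(w)=\Phi_l(\rho_w)$. We claim that
\begin{equation}\label{eq:cand}
\E\min_w\Phi(w)\le\EE(G)+6\xi.
\end{equation}

Let $l$ and $\sigma$ attain $\EE(G)$, and put $\rho_0(v,t)=\sigma(v)$. For
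$t=1,\dots,R$ in turn, set $c_{tj}=\rho_{t-1}(y_{tj})$, and obtain $\rho_t$
from $\rho_{t-1}$ by applying the rule \eqref{eq:greedy} on $V\times\{t\}$.
Then $\rho_R=\rho_w$ for the resulting string $w$. Given the points with first
index less than $t$, the average \eqref{eq:greedy} has independent terms and
expectation
\[
g_t(v,c)=\E_\omega\,J_l^{G(v,\omega)}(c,\rho_{t-1}(\omega)).
\]
The change in $\Phi_l$ is the sum of the changes caused by each of the two
arguments alone, plus a correction. The correction is at most $2$, and vanishes
unless both arguments are in $V\times\{t\}$. Thus
\[
\Phi_l(\rho_t)-\Phi_l(\rho_{t-1})\le
\frac2{Rn}\sum_{v\in V}\bigl(g_t(v,\rho_t(v,t))-g_t(v,\rho_{t-1}(v,t))\bigr)
+\frac2{R^2}.
\]
Each summand is at most twice the largest deviation of \eqref{eq:greedy} from
$g_t(v,c)$ over $c\in[K]$. By \eqref{eq:max}, its expectation is at most
$2\xi$. Summing over $t$ gives \eqref{eq:cand}. As $\Phi(w)\ge\EE(G)-\xi$ for
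all $w$, it follows that $\E|\min_w\Phi(w)-\EE(G)|\le8\xi$.

\medskip

{\it Selecting a candidate.} Choose $s'$ further independent uniform pairs in
$\Omega^2$, and let $\widehat\Phi(w)$ be the estimate of $\Phi(w)$ on these
pairs. By \eqref{eq:max}, $\E\max_w|\widehat\Phi(w)-\Phi(w)|\le\xi$. Let
$\widehat w$ be the first string that minimizes $\widehat\Phi$. Both
$\widehat w$ and $\widehat\Phi(\widehat w)$ depend on $G$ only through the
adjacencies among $k_0$ independent uniform nodes, and
\begin{equation}\label{eq:est}
\E|\widehat\Phi(\widehat w)-\EE(G)|\le9\xi,
\qquad
\E\,\Phi(\widehat w)\le\EE(G)+8\xi.
\end{equation}
Rounding $\rho_{\widehat w}$ and using \eqref{eq:round} proves (ii).

For (i), choose a uniform set $S$ of $m$ nodes, and run the procedure on
$G[S]$. By \eqref{eq:est}, its output $\widehat\Phi(\widehat w)$ is within
$9\xi$ of $\EE(G[S])$ in expectation. The joint distribution of the $k_0$
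sampled nodes is within total variation distance $k_0^2/m\le\xi$ of the uniform
distribution on $V^{k_0}$, because the two agree when conditioned on the nodes
being distinct. So by \eqref{eq:est} for $G$, the same output is within $10\xi$
of $\EE(G)$ in expectation. Hence $\E|\EE(G[S])-\EE(G)|\le19\xi\le\eps$. \qed

\end{document}
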